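# Embedded primes of Jacobian ideals and Faber's normal crossing conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any reduced hypersurface, we prove that the Jacobian ideal differs from the conductor exactly at the points that are not normal crossings. Hence every irreducible component of the non-normal-crossing locus gives an associated prime of the Jacobian ideal. It follows that a free divisor with normal crossings in codimension one has normal crossings everywhere. It also follows that a singular hypersurface has normal crossings if and only if its Jacobian ideal is radical of pure height two. This proves two conjectures of Faber, in every characteristic. Over $\mathbb C$ we also show that an irreducible hypersurface germ with radical Jacobian ideal is normal.

## 1. Introduction

We work either with schemes of finite type over an algebraically closed field $k$ of any characteristic, or with complex analytic spaces ($k=\mathbb C$). Points are closed points.

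Let $S$ be smooth of dimension $n\ge2$, and let $D\subset S$ be a reduced hypersurface with local equation $h$. Its *Jacobian ideal* is
$$J=J(D)=(h,\partial_1h,\dots,\partial_nh)\subset\mathcal O_S .$$
We say that $D$ has *normal crossings* at $x\in D$ if $h=z_1\cdots z_m$ for some formal coordinates $z_1,\dots,z_n$ at $x$. In the analytic case it is equivalent to use convergent coordinates.

Let $\Sigma\subset D$ be the set where this fails. We say that $D$ has *normal crossings in codimension one* if $\operatorname{codim}_S\Sigma\ge3$. The divisor $D$ is *free* if $\operatorname{Der}(-\log D)=\{\delta:\delta h\in(h)\}$ is locally free [Sa].

### The problem

Hauser asked whether normal crossings can be recognized from the Jacobian ideal (see [F1, §4.1]). Faber [F2] posed the following problems for complex germs.

* **Conjecture 1.** A free divisor with radical Jacobian ideal has smooth normalization. Equivalently, it has normal crossings.
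* **Question 5.** Does a free divisor with normal crossings in codimension one have normal crossings? By [F2, GS], this is equivalent to Conjecture 1.
* **Conjecture 2.** If the Jacobian ideal is radical and equidimensional of height two, then $D$ is free.
* **Question 2.** Which radical Jacobian ideals of height two are not equidimensional?

Faber uses the ideal $(\partial_1h,\dots,\partial_nh)$. When this ideal is radical, it contains $h$ and equals $J$. So her hypotheses imply the ones used below.

### Previous results

Conjecture 1 was known in the following cases:

* the singular scheme is Gorenstein, or the irreducible components are normal (Faber [F2]);
* the germ is quasihomogeneous (Liao–Schulze [LS]).

Faber [F2] and Granger–Schulze [GS] obtained normal crossings under the extra assumption that the normalization is smooth. To my knowledge both conjectures have remained open in general. Conjecture 1 is asked separately for surfaces in $\mathbb C^3$ in [F2, Question 1].

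### New results

Let $\nu:\bar D\to D$ be the normalization, and let $\mathfrak c=\operatorname{Ann}_{\mathcal O_S}(\nu_*\mathcal O_{\bar D}/\mathcal O_D)$ be the conductor. It is classical that $J\subset\mathfrak c$.

**Theorem A.** *For every reduced hypersurface $D$,*
$$\operatorname{Supp}(\mathfrak c/J)=\Sigma .$$
*The prime ideal of each irreducible component of a germ $(\Sigma,x)$ is an associated prime of $\mathcal O_{S,x}/J_x$. If that component has codimension $c$ in $S$, then*
$$\operatorname{pd}\operatorname{Der}(-\log D)_x\ge c-2 .$$
*In particular, if $D$ is free, then $\Sigma$ is empty or of pure codimension two in $S$.*

The bound is attained by generic arrangements of more than $c$ hyperplanes in $k^c$ [RT, Yu].

**Theorem B.** *For a reduced hypersurface germ $(D,x)$, the following are equivalent.*

1. *$D$ has normal crossings.*
2. *$D$ is free and has normal crossings in codimension one.*
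3. *$D$ is free and $J_x$ is radical.*
4. *$J_x$ is the unit ideal or an intersection of primes of height two.*

This proves Conjectures 1 and 2 and answers Question 5. Condition 4 solves Hauser's problem using the Jacobian ideal alone.

**Theorem C.** *A reduced complex hypersurface germ $D$ has radical Jacobian ideal if and only if, in suitable coordinates, it has an equation $h_1\cdots h_m$ such that*

* *the $h_i$ involve pairwise disjoint sets of variables, and*
* *each $D_i=\{h_i=0\}$ is normal and has radical Jacobian ideal.*

*In that case $J(D)=\bigcap_iJ(D_i)\cap\bigcap_{i<j}(h_i,h_j)$.*

This reduces Question 2 to normal hypersurfaces, whose Jacobian ideals have no components of height two. We do not classify the normal factors.

### The method

The associated-prime statement in Theorem A follows the pattern of the proof of the Rose–Terao–Yuzvinsky theorem by Burity, Ramos, Simis and Tohăneanu [BRST]. For a product $f_1\cdots f_m$ of general forms, they place $J$ inside the ideal $I$ of $(m-1)$-fold products. The quotient $I/J$ is the cokernel of a matrix built from the differentials of the factors. It is nonzero and of finite length, which forces the Jacobian ring to have depth zero.

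For an arbitrary divisor, which may be irreducible, the role of $I$ is played by the conductor $\mathfrak c$. The two agree when the factors are normal. The comparison of $J$ with $\mathfrak c$ already appears in [Do, GS, F2]. What was missing is a proof that $\mathfrak c/J$ is nonzero at *every* point of $\Sigma$.

We view $\mathfrak c/J$ as the cokernel of a map of top-degree differential forms. We then determine exactly when that map is onto, for spaces of any codimension (Theorem 2).

The main step is a smoothness criterion for normal points (Proposition 1). Two cases of it were known: Cohen–Macaulay points, by Kunz–Waldi [KW], and isolated complex singularities [NI]. Our proof is independent of those results and needs neither restriction. In the situation of Conjecture 1 the normalization is Cohen–Macaulay, so [KW] could replace Proposition 1 there. Theorem A uses the general statement.

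## 2. Notation and quoted results

Let $X$ be reduced of pure dimension $N\ge1$, and write $\Omega^N_X=\bigwedge^N\Omega^1_X$. For functions $g_1,\dots,g_N$, put $d\mathbf g=dg_1\wedge\dots\wedge dg_N$.

If $X$ is normal, $\omega_X$ denotes the reflexive sheaf of $N$-forms that are regular on the smooth locus. Its stalk $\omega$ at $x$ is the canonical module of $R=\mathcal O_{X,x}$. That is, if $t_1,\dots,t_N$ is a system of parameters and $P=k[[t_1,\dots,t_N]]$, then
$$\widehat\omega\cong\operatorname{Hom}_P(\widehat R,P).$$
All our local rings are excellent, so normalization commutes with completion.

We use the following standard results.

**(V) Vanishing** ([KMM, Theorem 1-2-3]; analytic case [Na, §3]). In characteristic zero, let $\pi:Y\to X$ be a projective resolution, and let $L$ be a globally generated line bundle on $Y$. Then $R^i\pi_*(\omega_Y\otimes L)=0$ for $i>0$. Recall also that $\pi_*\omega_Y$ does not depend on the resolution.

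**(C) The Cartier operator** [BK, §1.3]. On a variety in characteristic $p>0$, there is an additive operator $C$ on rational $N$-forms such that
$$C(a^p\eta)=a\,C(\eta),\qquad C\big((g_1\cdots g_N)^{p-1}d\mathbf g\big)=d\mathbf g .$$
It preserves regular forms on smooth open sets. Hence it preserves $\omega_X$ when $X$ is normal.

**(A) Adjunction.** Let $x_1,\dots,x_n$ be local coordinates on $S$. The dualizing sheaf $\omega_D$ is generated by the Poincaré residue $\sigma$, which is the meromorphic form on $D$ satisfying
$$dx_1\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_n=(-1)^{i-1}(\partial_ih)\,\sigma\qquad(1\le i\le n).$$
Duality for the finite map $\nu$ gives the equality of sheaves of meromorphic forms
$$\nu_*\omega_{\bar D}=\mathcal Hom(\nu_*\mathcal O_{\bar D},\omega_D)=\mathfrak c\,\sigma .$$

**(G) Grothendieck's connectedness theorem** [BS, §19.2]. Let $B$ be a complete local domain of dimension $d$, and let $Z\subset\operatorname{Spec}B$ be defined by $r$ nonunits. Suppose $Z=Z_1\cup Z_2$, with $Z_1,Z_2$ closed and neither contained in the other. Then $\dim(Z_1\cap Z_2)\ge d-r-1$. By completion, the same holds on a normal analytic germ.

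**(S) Faber's criterion** [F1, §3.2]. Let $D_1=\{f=0\}$ and $D_2=\{g=0\}$ be reduced complex germs without a common component. They have equations in disjoint sets of variables, in suitable coordinates, if and only if
$$J(D_1\cup D_2)=(f,g)\cap J(D_1)\cap J(D_2).$$

## 3. When Kähler forms generate the canonical module

**Proposition 1.** *Let $x$ be a normal point of $X$. Put $R=\mathcal O_{X,x}$ and $\omega=\omega_{X,x}$, and let $M\subset\omega$ be the image of $\Omega^N_{X,x}$. Suppose that either*

* *$M=\omega$, or*
* *$\operatorname{char}k=0$ and $M=(\pi_*\omega_Y)_x$ for a resolution $\pi:Y\to X$.*

*Then $X$ is smooth at $x$.*

**Proof.** Let $\mathfrak m$ be the maximal ideal of $R$. The module $M$ is generated by the forms $d\mathbf g$ with $g_1,\dots,g_N\in\mathfrak m$.

Since $k$ is infinite, $\mathfrak m$ has a reduction $\mathfrak a=(t_1,\dots,t_N)$. Thus there is an $r$ with $\mathfrak m^{r+j}=\mathfrak a^j\mathfrak m^r$ for all $j\ge0$. We first prove that
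$$\mathfrak mM=\mathfrak aM\quad\text{and}\quad t_1,\dots,t_N\text{ is an $M$-regular sequence.}\tag{$*$}$$

*Step 1: proof of $(*)$ in characteristic zero.* We use the Koszul complex from the algebraic proof of Skoda's theorem [La, §9.6].

Since $M\subset(\pi_*\omega_Y)_x\subset\omega$, either hypothesis gives $M=(\pi_*\omega_Y)_x$. Shrink $X$ and choose $\pi$ projective such that the ideal of $x$ pulls back to an invertible ideal $\mathcal O_Y(-F)$. Because $\mathfrak a$ is a reduction of $\mathfrak m$, the functions $t_1,\dots,t_N$ generate $\mathcal O_Y(-F)$, after shrinking $X$ again. Put
$$M_j=\big(\pi_*\omega_Y(-jF)\big)_x ,$$
so that $M=M_0\supset M_1\supset\cdots$.

Let $E$ be a component of $F$, of multiplicity $a\ge1$. Let $z$ be an equation of $E$ at a general point. For $g_i\in\mathfrak m$ we can write $\pi^*g_i=z^au_i$, so
$$\pi^*dg_i=z^a\,du_i+az^{a-1}u_i\,dz .$$
Since $dz\wedge dz=0$, the form $\pi^*d\mathbf g$ vanishes along $E$ to order at least $Na-1\ge(N-1)a$. Hence $M\subset M_{N-1}$, and so
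$$M=M_0=M_1=\dots=M_{N-1}.\tag{1}$$

The $t_i$ generate $\mathcal O_Y(-F)$, so their twisted Koszul complex
$$0\to\textstyle\bigwedge^Nk^N\otimes\omega_Y\to\dots\to\bigwedge^1k^N\otimes\omega_Y(-(N-1)F)\to\omega_Y(-NF)\to0$$
is exact. By (V), no term has higher direct images. The complex therefore stays exact after applying $\pi_*$. By (1), the resulting complex of stalks is
$$0\to\textstyle\bigwedge^Nk^N\otimes M\to\dots\to\bigwedge^1k^N\otimes M\to M_N\to0 .$$
So the Koszul homology $H_i(t_1,\dots,t_N;M)$ vanishes for $i>0$, and the sequence is $M$-regular. Exactness on the right gives $M_N=\mathfrak aM$. Therefore
$$\mathfrak mM=\mathfrak mM_{N-1}\subset M_N=\mathfrak aM .$$

*Step 2: proof of $(*)$ in characteristic $p$.* Here $M=\omega$, so $C(M)\subset M$. Put $\tau=t_1\cdots t_N$. For $q=p^e$, put $\mathfrak a^{[q]}=(t_1^q,\dots,t_N^q)$. By (C),
$$C^e(\mathfrak a^{[q]}M)\subset\mathfrak aM,\qquad C^e\big((g_1\cdots g_N)^{q-1}d\mathbf g\big)=d\mathbf g .\tag{2}$$

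The first half of $(*)$ follows as in Skoda's theorem for test ideals [HT]. Take $q>r$. Then
$$\mathfrak m^{q+N(q-1)}\subset\mathfrak a^{N(q-1)+1}\subset\mathfrak a^{[q]} .$$
For $f,g_1,\dots,g_N\in\mathfrak m$, we obtain from (2)
$$f\,d\mathbf g=C^e\big(f^q(g_1\cdots g_N)^{q-1}d\mathbf g\big)\in\mathfrak aM .$$
Thus $\mathfrak mM=\mathfrak aM$.

Next let $V=M/\mathfrak aM$. It is a finite-dimensional $k$-vector space, spanned by the classes of the forms $d\mathbf g$ with $g_i\in\mathfrak m$. By (2), the rule $T(\eta)=C(\tau^{p-1}\eta)$ defines a $p^{-1}$-linear map $T:V\to V$. Its iterates are $T^e(\eta)=C^e(\tau^{q-1}\eta)$.

We have
$$(g_1\cdots g_N)^{p-1}d\mathbf g\in\mathfrak m^{N(p-1)}M=\mathfrak a^{N(p-1)}M\subset\tau^{p-1}M+\mathfrak a^{[p]}M .$$
Applying $C$ shows that the class of $d\mathbf g$ lies in $T(V)$. Since $k$ is perfect, $T$ is surjective, and hence bijective.

Now suppose that
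$$\sum_{|\beta|=s}t^\beta\eta_\beta\in\mathfrak a^{s+1}M,\qquad\eta_\beta\in M .$$
Fix $\alpha$ with $|\alpha|=s$. Choose $q=p^e>s$ and multiply the relation by $\prod_it_i^{q-1-\alpha_i}$. Every multi-index $\beta\ne\alpha$ with $|\beta|\ge s$ has $\beta_i>\alpha_i$ for some $i$. Hence $\tau^{q-1}\eta_\alpha\in\mathfrak a^{[q]}M$.

By (2), $T^e$ kills the class of $\eta_\alpha$. Since $T$ is injective, $\eta_\alpha\in\mathfrak aM$. This says that $t_1,\dots,t_N$ is $M$-quasi-regular. For a finite module over a Noetherian local ring, a quasi-regular sequence in the maximal ideal is regular [Ma, Theorem 16.3]. This proves $(*)$.

*Step 3: $(*)$ implies smoothness.* By $(*)$, $M$ is a maximal Cohen–Macaulay module over the normal domain $R$, so it is reflexive. It agrees with $\omega$ on the smooth locus, hence in codimension one. Therefore $M=\omega$.

Let $P=k[[t_1,\dots,t_N]]\subset\widehat R$. The $P$-module $\widehat\omega\cong\operatorname{Hom}_P(\widehat R,P)$ has depth $N$, so it is free. The normal domain $\widehat R$ is reflexive over $P$. Hence $\widehat R\cong\operatorname{Hom}_P(\widehat\omega,P)$ is also free over $P$. It follows that
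$$\omega/\mathfrak a\omega\cong\operatorname{Hom}_k(R/\mathfrak a,k)$$
as $R$-modules. The right side has annihilator $\mathfrak a$. By $(*)$, the left side is killed by $\mathfrak m$. So $\mathfrak m=\mathfrak a$ is generated by $N$ elements, and $R$ is regular. ∎

We now drop normality. Write $T_xX$ for the Zariski tangent space.

**Theorem 2.** *Let $X$ be reduced of pure dimension $N\ge1$, with normalization $\nu:\bar X\to X$. Let $\nu^{-1}(x)=\{y_1,\dots,y_m\}$. The following are equivalent.*

*(a) The map $\Omega^N_X\to\nu_*\omega_{\bar X}$ is surjective at $x$.*

*(b) $\bar X$ is smooth at every $y_i$, and $d\nu$ induces an injection*
$$\bigoplus_{i=1}^m\textstyle\bigwedge^NT_{y_i}\bar X\longrightarrow\bigwedge^NT_xX .$$

*In characteristic zero, they are also equivalent to:*

*(c) For a resolution $\pi:Y\to X$, the map $\Omega^N_X\to\pi_*\omega_Y$ is surjective at $x$.*

Condition (b) says that the branches of $X$ at $x$ are smooth and that their tangent spaces have linearly independent Plücker vectors.

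**Proof.** Assume (a) or (c). The map in question factors through $\nu_*\Omega^N_{\bar X}$, and its target at $x$ is a direct sum indexed by the $y_i$. So Proposition 1 applies to each $(\bar X,y_i)$, and $\bar X$ is smooth at these points.

Thus each of the three conditions implies smoothness at the $y_i$, and we may assume it. The maps in (a) and (c) are then both equal to
$$\varphi:\Omega^N_{X,x}\to\bigoplus_i\Omega^N_{\bar X,y_i}.$$
Evaluating forms at $x$ and at the $y_i$ gives
$$\bar\varphi:\textstyle\bigwedge^NT_x^*X\to\bigoplus_i\bigwedge^NT^*_{y_i}\bar X ,$$
which is dual to the map in (b). If $\varphi$ is surjective, then so is $\bar\varphi$, and (b) holds.

Conversely, assume (b). Each $d\nu_{y_i}$ is injective, so $\mathfrak m_x$ generates each $\mathfrak m_{y_i}$. Hence $\bar\varphi$ is the reduction of $\varphi$ modulo $\mathfrak m_x$. It is surjective, so $\varphi$ is surjective by Nakayama's lemma. ∎

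## 4. Proofs of Theorems A and B

**Proof of Theorem A.** By (A), the image of $\Omega^{n-1}_D$ in $\nu_*\omega_{\bar D}=\mathfrak c\,\sigma$ is $J\sigma$. Both $J$ and $\mathfrak c$ contain $h$, so locally
$$\mathfrak c/J\cong\operatorname{coker}\big(\Omega^{n-1}_D\to\nu_*\omega_{\bar D}\big).$$
To prove that the support is $\Sigma$, it suffices to show that condition (b) of Theorem 2, for $X=D$, means normal crossings.

Factor $h=h_1\cdots h_m$ into irreducibles in $\widehat{\mathcal O}_{S,x}$. The factors correspond to the points $y_i$. More precisely, $\widehat{\mathcal O}_{\bar D,y_i}$ is the normalization of $\widehat{\mathcal O}_{S,x}/(h_i)$.

Suppose $\bar D$ is smooth at $y_i$ and $d\nu_{y_i}$ is injective. Then $\widehat{\mathcal O}_{S,x}\to\widehat{\mathcal O}_{\bar D,y_i}$ is onto, so the branch $\{h_i=0\}$ is smooth. The converse is clear.

For a smooth branch, consider the isomorphism $\bigwedge^{n-1}T_xS\cong T_x^*S$ given by a volume form. It takes the line $\bigwedge^{n-1}T_{y_i}\bar D$ to the line spanned by $dh_i(x)$. Therefore (b) holds if and only if $dh_1(x),\dots,dh_m(x)$ are linearly independent. This is the normal crossing condition.

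So $\operatorname{Supp}(\mathfrak c/J)=\Sigma$. In particular, $\Sigma$ is a closed algebraic or analytic subset.

Put $A=\mathcal O_{S,x}$, and let $\mathfrak p$ be the prime of a component of $(\Sigma,x)$, of height $c$. It is minimal in the support of $(\mathfrak c/J)_x$. Hence
$$\mathfrak p\in\operatorname{Ass}\,(\mathfrak c/J)_x\subset\operatorname{Ass}(A/J_x).$$
Localizing at $\mathfrak p$ and using the Auslander–Buchsbaum formula gives $\operatorname{pd}A/J_x\ge c$. The exact sequence
$$0\to\operatorname{Der}(-\log D)_x\to A^{n+1}\xrightarrow{(h,\partial_1h,\dots,\partial_nh)}A\to A/J_x\to0\tag{3}$$
then gives $\operatorname{pd}\operatorname{Der}(-\log D)_x\ge c-2$.

Finally, $c\ge2$ because $D$ is reduced. If $D$ is free, it follows that $c=2$. ∎

The next lemma is known over $\mathbb C$ [F2, GS]. We include a proof valid in all characteristics.

**Lemma 3.** *If the subspace defined by $J$ is smooth of codimension two in $S$ at $z$, then $D$ has normal crossings at $z$, with two branches. Consequently, if $J_x$ is radical, then $D$ has normal crossings in codimension one near $x$.*

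**Proof.** Work in $\widehat{\mathcal O}_{S,z}=k[[u,v,w_3,\dots,w_n]]$, with maximal ideal $\mathfrak n$ and $J=(u,v)$. Since $h,\partial_uh,\partial_vh\in(u,v)$, we have $h\in(u,v)^2$. Write
$$h=au^2+buv+cv^2,\qquad Q=a(0)u^2+b(0)uv+c(0)v^2 .$$
Modulo $\mathfrak nJ$, the elements $h$ and $\partial_{w_i}h$ vanish, while $\partial_uh\equiv\partial_uQ$ and $\partial_vh\equiv\partial_vQ$. So $\partial_uQ$ and $\partial_vQ$ span the two-dimensional space $J/\mathfrak nJ$. Hence $Q$ is neither zero nor a square.

After a linear change of $u,v$, we have $Q=uv$. Then $a,c\in\mathfrak n$ and $b(0)=1$. Hensel's lemma gives $\lambda\in\mathfrak n$ with $a\lambda^2-b\lambda+c=0$. Thus
$$h=(u+\lambda v)\big(au+(b-a\lambda)v\big),$$
and the two factors have linear parts $u$ and $v$.

If $J_x$ is radical, then $J$ is radical near $x$. The first assertion then applies at a general point of every codimension two component of $\operatorname{Sing}D$. ∎

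**Proof of Theorem B.** We may assume that $D$ is singular at $x$. Put $A=\mathcal O_{S,x}$.

*1 implies 2 and 3.* If $h=z_1\cdots z_m$, then $J\widehat A$ is generated by the $(m-1)$-fold products of the $z_i$. This ideal is radical, and it is perfect of height two by the Hilbert–Burch theorem. Both properties descend to $J_x$. By (3), $D$ is free.

*2 implies 1.* By Theorem A, every component of $(\Sigma,x)$ has codimension two in $S$. By hypothesis there is no such component.

*3 implies 4.* By (3), $\operatorname{pd}A/J_x\le2$. So every associated prime of $A/J_x$ has height at most two. Its height is at least two because $D$ is reduced.

*4 implies 1.* All associated primes of $A/J_x$ have height two. By Theorem A, every component of $(\Sigma,x)$ has codimension two in $S$. By Lemma 3 there is no such component. ∎

We record two consequences. The first includes a negative answer to Liao's question [Li] whether there are free Du Bois divisors that are not normal crossing.

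**Corollary 4.** *For a free divisor $D$ over $\mathbb C$, each of the following is equivalent to $D$ having normal crossings:*

* *the local fundamental groups of $S\setminus D$ are abelian;*
* *the residues of all logarithmic $1$-forms along $D$ are weakly holomorphic;*
* *$D$ has Du Bois singularities.*

**Proof.** Normal crossing divisors have all three properties. Each property implies normal crossings in codimension one. For the first this is [Sa, (2.13)], for the second it is the main theorem of [GS], and for the third it is [Li, Proposition 3.5]. Now apply Theorem B. ∎

The second extends the depth statement of [RT, Yu], and that of [BRST] for general forms. The components here may be singular.

**Corollary 5.** *Let $f\in R=k[x_1,\dots,x_n]$ be a reduced form whose degree is nonzero in $k$. Suppose $V(f)\subset\mathbb P^{n-1}$ has normal crossings and $f$ is not a product of linearly independent linear forms. Then $R/(\partial_1f,\dots,\partial_nf)$ has depth zero.*

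**Proof.** For the affine cone, $\Sigma=\{0\}$. Apply Theorem A and Euler's formula. ∎

## 5. Proof of Theorem C

We now work with complex analytic germs. The next proof combines Theorem A with a local form of the Fulton–Hansen argument that double points force ramification [FH].

**Proposition 6.** *An irreducible hypersurface germ $(D,x)$ with radical Jacobian ideal is normal.*

**Proof.** Choose a representative on which $J$ is radical. By Serre's criterion, the non-normal locus $B$ of $D$ is the union of the $(n-2)$-dimensional components of $\operatorname{Sing}D$. Suppose that $x\in B$.

Since $(D,x)$ is irreducible, $\nu^{-1}(x)$ is a single point $y$. Consider
$$Z=\{(a,b)\in\bar D\times\bar D:\nu(a)=\nu(b)\}.$$
It is defined by $n$ equations in a normal space of dimension $2n-2$. It is finite over $D$, so $\dim Z\le n-1$. Hence the diagonal $\Delta$ is an irreducible component of $Z$ at $(y,y)$. Let $Z'$ be the closure of $Z\setminus\Delta$, which is the union of the other components.

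By Lemma 3, a general point of $B$ has two preimages in $\bar D$. Such points accumulate at $x$, and $\nu$ is proper, so $(y,y)\in Z'$. By (G),
$$\dim_{(y,y)}(Z'\cap\Delta)\ge(2n-2)-n-1=n-3 .$$
Let $W\subset D$ be the image of $Z'\cap\Delta$. It is analytic, contains $x$, and has dimension at least $n-3$ at $x$.

Every point of $Z\setminus\Delta$ maps to a non-normal point of $D$. Since $B$ is closed, $W\subset B$.

If $D$ has normal crossings at $\nu(a)$, then $\nu$ is injective near $a$, so $(a,a)\notin Z'$. Thus $W\subset\Sigma$.

By Lemma 3, $\dim\Sigma\le n-3$. So some component $W_0$ of $(W,x)$ has dimension $n-3$ and is a component of $(\Sigma,x)$. By Theorem A, its prime is associated to $\mathcal O_{S,x}/J_x$. Since $J_x$ is radical, this prime is minimal over $J_x$. Hence $W_0$ is a component of $(\operatorname{Sing}D,x)$.

But $W_0\subset B\subset\operatorname{Sing}D$, and $B$ has pure dimension $n-2$. This is a contradiction. ∎

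**Proof of Theorem C.** Suppose first that $D=D_1\cup D_2$, with equations $f(u)$ and $g(v)$ in disjoint sets of variables. We claim that $J(D)$ is radical if and only if $J(D_1)$ and $J(D_2)$ are.

The ideal $(f,g)$ is radical, since it defines a product of reduced spaces. So the "if" part follows from (S).

For the converse, take a small $v_0$ with $g(v_0)\ne0$. At $(0,v_0)$ we have $J(D_1)=J(D)$, and this ideal is radical. Since $J(D_1)$ is invariant under translation in $v$, it is radical at the origin. The same argument applies to $D_2$. This proves the claim.

The "if" part of Theorem C follows from the claim by induction on $m$.

Now assume that $J(D)$ is radical. We use induction on the number of irreducible components. If $D$ is irreducible, it is normal by Proposition 6; the case of one variable is trivial. Otherwise write $D=D_1\cup D_2$, with coprime equations $f$ and $g$. The product rule gives
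$$J(D)\subset(f,g)\cap J(D_1)\cap J(D_2).$$
Both sides have zero set $\operatorname{Sing}D$, and the left side is radical. So they are equal. By (S), we may take $f$ and $g$ in disjoint sets of variables. By the claim, both have radical Jacobian ideals. Apply the induction hypothesis to each, in its own variables.

Finally, $J(D)\subset\bigcap_iJ(D_i)\cap\bigcap_{i<j}(h_i,h_j)$ by the product rule. Again the zero sets agree and $J(D)$ is radical, so equality holds. ∎
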